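\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\pp}{\mathsf p}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Img}{Im}
\allowdisplaybreaks

\title{Estimating multi-index models\\ without a linear conditional mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the multi-index model $\E[Y|X]=g(A^\top X)$, with $A\in\R^{D\times d}$, response-conditional least squares estimates the index space at the rate $\sqrt{D/N}$, provided that the predictor has a linear conditional mean and the method is exhaustive. We determine what is possible when both requirements are dropped, for links of any smoothness $s>1$ and sub-Gaussian predictors with bounded marginal densities. If $d\le 2s$, the minimax rate is still $\sqrt{D/N}$, with constants independent of $D$. It is attained by iterating least squares over matched pairs of observations. If $d>2s$, then $N^{-1/2}$-consistency is impossible, even for predictors whose density is arbitrarily close in ratio to a Gaussian one. For fixed $D$ the minimax rate is then $N^{-(s+1)/(d+2)}(\log N)^{-\Theta(1)}$. In particular, the restriction $d\le4$ in the known results for twice differentiable links is necessary, and the known rate $N^{-2/d}$ for $d>4$ improves to the optimal power $N^{-3/(d+2)}$.
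\end{abstract}

\section{Introduction}

Regression in many dimensions becomes feasible when the response depends on the predictor through a few linear features. The \emph{multi-index model} expresses this for $X\in\R^D$ and $Y\in\R$ as
\begin{equation}\label{eq:model}
Y=g(A^\top X)+\zeta,\qquad \E[\zeta|X]=0 .
\end{equation}
Here $A\in\R^{D\times d}$ has orthonormal columns, $d<D$, and both $A$ and the \emph{link} $g$ are unknown. We write $f:=g(A^\top\cdot)$ and $P:=AA^\top$. Given $N$ independent copies of $(X,Y)$, the first task is to estimate the projection $P$ onto the \emph{index space} $\Img(A)$.

Klock, Lanteri and Vigogna \cite{KLV} proved that response-conditional least squares (RCLS) with $J$ level sets has error at most $C(J)\sqrt{(D+u)/N}$ with probability $1-e^{-u}$. Their result rests on the \emph{linear conditional mean} (LCM) assumption $\E[X|PX]=PX$, which ties the law of the predictor to the unknown index space. Moreover, the target of RCLS is a subspace of $\Img(A)$. This subspace is the whole index space only under a rank condition, and it is trivial for an even link with Gaussian predictor and independent noise.

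In this work we remove both restrictions for smooth links, and we find the price of doing so. The rate $\sqrt{D/N}$ survives precisely when $d$ is at most twice the smoothness of the link. Beyond this threshold we identify a slower minimax rate.

\subsection{Related work on index space estimation}

Table \ref{tab} summarizes the available guarantees. Inverse regression \cite{Li} and RCLS reach $N^{-1/2}$ through LCM. The same rate is possible if the density of $X$ is known \cite{YXKH}, or if this density and certain conditional moments are smooth enough to be estimated accurately \cite{MZ}.

Without such information, the best results we know are those of structural adaptation, for links of smoothness $s=2$. It achieves $N^{-1/2}$ for $d\le3$ \cite{HJPS}. Dalalyan, Juditsky and Spokoiny \cite{DJS} obtained $N^{-1/2}\vee N^{-2/d}$ up to logarithms, under regularity conditions on the design. The lower bounds we know for the index space are of order $N^{-1/2}$ \cite{LLHL,HTL}, and do not tell whether the restriction $d\le4$ is necessary.

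\begin{table}[h]
\centering\small
\begin{tabular}{lll}
\toprule
Method & Main requirement & Rate in $N$\\
\midrule
Inverse regression, RCLS \cite{Li,KLV} & LCM and exhaustiveness & $N^{-1/2}$\\
Smoothed gradients \cite{YXKH} & known density & $N^{-1/2}$\\
Semiparametric equations \cite{MZ} & smooth density and moments & $N^{-1/2}$\\
Structural adaptation \cite{HJPS,DJS} & regular design, $s=2$ & $N^{-1/2}\vee N^{-2/d}$, up to logs\\
This work & bounded marginal densities, $s>1$ & $N^{-1/2}\vee N^{-(s+1)/(d+2)}$\\
\bottomrule
\end{tabular}
\caption{Upper bounds for the estimation of the index space.}\label{tab}
\end{table}

Our methods owe much to recent work on variance estimation under a rough design. The two-scale contrast of Section \ref{sec:method}, a close pair corrected by interpolation on a larger cell, is due to Aronow and Lopatto \cite{AL} and to Dobriban, Mukherjee, Robins and Wang \cite{DMRW}. It builds on the close pairs of \cite{RLTV}. Our lower bound adapts the strategy of \cite{AL}: moments weighted by a random design density are matched by means of cardinal polynomials, at a cost measured by a tensor norm. Correlating the design with the regression function in lower bounds goes back at least to \cite{RTLV}. Iterative refinement of the index space is the principle of \cite{HJPS}.

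The additional difficulty here is that the unknown parameter sits inside the link. Pairs must therefore be matched in coordinates that are themselves being estimated, and in the lower bound the perturbation of the link rotates together with the index space.

\subsection{Content and contributions of this work}

\paragraph{Index space estimation.}
We introduce \emph{matched-pair least squares} (MPLS) and prove, with probability $1-e^{-u}$,
\begin{equation}\label{eq:rate}
\|\hat P-P\|_F\le C\,r(N,D+u),\qquad r(N,v):=\sqrt{\frac vN}+\frac{v^{1/(d+2)}}{N^{(s+1)/(d+2)}}
\end{equation}
(Theorem \ref{thm:upper}). The constant does not depend on $D$, and the density of $X$ need be neither smooth nor bounded below. The second term of $r$ is a weighted geometric mean of $\sqrt{v/N}$ and $N^{-s/d}$, so
\begin{equation}\label{eq:mean}
r(N,v)\le 2\big(\sqrt{v/N}\vee N^{-s/d}\big).
\end{equation}
For $d\le2s$ we thus obtain the RCLS rate for the whole index space, without LCM. If LCM happens to hold, a variant attains this rate for every $d$ (Theorem \ref{thm:lcm}). In exchange we assume a smooth link and bounded marginal densities, which \cite{KLV} do not need for index estimation.

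\paragraph{Minimax rates.}
The bound \eqref{eq:rate} is optimal up to constants whenever $D\ge N^{1-2s/d}$, hence always if $d\le2s$. For $d>2s$ and fixed $D$, the minimax rate lies between
\[
N^{-\frac{s+1}{d+2}}(\log N)^{-4d-3}\qquad\text{and}\qquad N^{-\frac{s+1}{d+2}}(\log N)^{-c}
\]
for some $c>0$ (Corollary \ref{cor:minimax}). So the exponent is sharp, but the rate is not a pure power of $N$. We do not determine the exact power of the logarithm, nor the sharp dependence on $D$ when $D<N^{1-2s/d}$.

\subsection{Organization of the paper}

Section \ref{sec:method} defines MPLS and Section \ref{sec:guarantees} analyzes it. Section \ref{sec:minimax} gives the lower bound and the minimax rates, and Section \ref{sec:regression} the consequence for regression. The longer proofs are in the Appendix.

\subsection{General notation}

We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_F$, $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product. The sub-Gaussian and sub-exponential norms $\|\cdot\|_{\psi_2}$, $\|\cdot\|_{\psi_1}$ are as in \cite{V}. If $\|X\|_{\psi_2}\le\sigma$, then $\|\Delta X\|$ has sub-Gaussian norm at most $\sigma\|\Delta\|_F$ for every matrix $\Delta$. We use this fact without further mention.

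Let $s=s_1+s_2>1$ with $s_1\in\mathbb N$ and $s_2\in(0,1]$, and let $\alpha:=(s-1)\wedge1$. We write $\|g\|_{C^s}\le L$ if the derivatives of order $0,\dots,s_1$ have operator norm at most $L$, and the last one is $s_2$-H\"older with constant $L$. In this case $\nabla g$ is $\alpha$-H\"older with constant $L$.

For $B\in\R^{D\times d}$ with orthonormal columns, $B_\perp$ is an orthonormal basis of $\Img(B)^\perp$, and
\[
\dist(B):=\|B_\perp^\top A\|_F=\|(I-P)B\|_F=\|BB^\top-P\|_F/\sqrt2 .
\]
Unless stated otherwise, $C,c>0$ depend only on $d$, $s$ and the constants in Assumptions \ref{A1}--\ref{A3} below.

\section{Index space estimation by matched-pair least squares}\label{sec:method}

MPLS starts from a pilot fit $f_0=g_0(B_0^\top\cdot)$ whose error is a small constant $\tau$. Lemma \ref{lem:pilot} provides one. The index estimate is then refined repeatedly on fresh data.

\paragraph{Linearization.}
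Let $B$ be the current estimate, and set $Z:=B^\top X$, $W:=B_\perp^\top X$ and $g_B(z):=f(Bz)$. If $A^\top B$ is invertible, then
\begin{equation}\label{eq:theta}
f(X)=g_B(Z+\Theta W),\qquad \Img(A)=\Img(B+B_\perp\Theta^\top),\qquad \Theta:=(A^\top B)^{-1}A^\top B_\perp .
\end{equation}
Thus $Y\approx g_B(Z)+\nabla g_B(Z)^\top\Theta W+\zeta$. A crude substitute for $\nabla g_B$ is enough. We use $\psi(z)$, the average of $B^\top\nabla f_0(B\,\cdot)$ over the ball of radius $\tau^{1/4}$ around $z$. The term $g_B(Z)$ must be removed much more accurately, and we do so by differencing.

\paragraph{Refinement step with parameters $(\nu,v)$.}
Draw a batch whose size is Poisson with mean $\nu$, and put
\[
h:=\nu^{-1/d},\qquad J:=\big\lceil(\nu h^{2s}/v)^{1/(d+2)}\big\rceil,\qquad n:=\nu J^{-d}.
\]
Partition $\R^d$ into cubes of side $h$, and each cube into $J^d$ equal subcubes. Let $\pp(t)\in\R^q$ list the monomials of degree at most $s_1$, and let $m:=q+2$. Call a cube $Q$ \emph{matched} if it contains exactly $m$ projected observations, numbered $Z_1,\dots,Z_m$ in order of appearance, and $Z_1,Z_2$ lie in the same subcube.

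For a matched cube, let $t_i\in[0,1)^d$ be the rescaled position of $Z_i$, and let $V:=[\pp(t_3)|\cdots|\pp(t_m)]$. Define
\[
c_1:=\det V,\qquad c_2:=-\det V,\qquad (c_3,\dots,c_m)^\top:=\adj(V)\big(\pp(t_2)-\pp(t_1)\big).
\]
These weights satisfy
\begin{equation}\label{eq:contrast}
\sum_i c_i\pp(t_i)=0,\qquad |c_1|=|c_2|\le C,\qquad |c_i|\le C/J\quad(i\ge3).
\end{equation}
Each matched cube gives one row of an ordinary least squares problem:
\[
R_Q:=\sum_i c_iY_i,\qquad \xi_Q:=\psi(Z_1)\Big(\sum_i c_iW_i\Big)^{\!\top},\qquad
\hat\Theta\in\operatorname*{argmin}_{\Theta'}\sum_Q\big(R_Q-\langle\Theta',\xi_Q\rangle\big)^2 .
\]
The step returns an orthonormal basis $B^+$ of $\Img(B+B_\perp\hat\Theta^\top)$.

\begin{algorithm}[MPLS]\label{alg}
Given $u\ge1$, let $v:=D+u$ and $k_*:=\lceil\frac12\log_2(N/v)\rceil$.
\begin{enumerate}[nosep]
\item Compute the pilot on $\lceil Cv\rceil$ observations, and set $B:=B_0$.
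\item For $k=k_*,\dots,1$, replace $B$ by the output of the refinement step on fresh observations, with parameters $\nu_k:=2^{-k-3}N$ and $v_k:=v+k+1$.
\item Return $\hat P:=BB^\top$. If the sample is exhausted earlier, return an arbitrary projection.
\end{enumerate}
\end{algorithm}

\begin{remark}[Algorithmic complexity]
All refinement steps together take $O(ND^2)$ operations, as RCLS does. The pilot of Lemma \ref{lem:pilot} takes $e^{O(D)}v$ operations, which is exponential in $D$ but independent of $N$. Any other pilot with $\|g_0\|_{C^s}\le L$ satisfying \eqref{eq:pilot} may be used. The tuning requires $d$, $s$ and the constants in the assumptions.
\end{remark}

\section{Guarantees for MPLS}\label{sec:guarantees}

Let $\mathcal M$ be the class of models \eqref{eq:model} with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\|X\|_{\psi_2}\le\sigma$ and $\|\zeta\|_{\psi_2}\le\sigma$.
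\item\label{A2} $\|g\|_{C^s}\le L$ and $\E[\nabla g(A^\top X)\nabla g(A^\top X)^\top]\succeq\gamma I_d$, with $\gamma>0$.
\item\label{A3} For every $U\in\R^{D\times k}$ with $k\le2d$ orthonormal columns, $U^\top X$ has a density bounded by $M$.
\end{enumerate}
The second part of \ref{A2} says that all $d$ indices are needed. Assumption \ref{A3} does not involve $A$. It holds with $M$ independent of $D$ for isotropic log-concave laws, and for independent coordinates with bounded densities \cite{RV}. For fixed $D$ it holds for every bounded density with bounded support.

\begin{lemma}[Pilot]\label{lem:pilot}
For every $\tau\in(0,1)$ there is a constant $C_\tau$ and a set of at most $e^{C_\tau D}$ functions $\tilde g(\tilde A^\top\cdot)$, with $\|\tilde g\|_{C^s}\le L$ and $\tilde A^\top\tilde A=I_d$, such that the following holds throughout $\mathcal M$. Let $f_0=g_0(B_0^\top\cdot)$ be the least squares fit in this set on at least $C_\tau(D+u)$ observations. With probability at least $1-e^{-u}$, the error $F:=f_0-f$ satisfies
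\begin{equation}\label{eq:pilot}
\|F(X)\|_{L^2}+\|\nabla F(X)\|_{L^2}\le\tau .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app:pilot}. Since $B_{0\perp}^\top\nabla f_0=0$, \ref{A2} and \eqref{eq:pilot} give
\[
\gamma\dist(B_0)^2\le\E\|B_{0\perp}^\top\nabla f(X)\|^2\le\tau^2 .
\]
In Lemmas \ref{lem:geom}--\ref{lem:cubes} and Proposition \ref{prop:step} we fix a pilot satisfying \eqref{eq:pilot} and a matrix $B$ with $\dist(B)\le\tau/\sqrt\gamma$. We assume that $\tau$ is small. The constants in the three lemmas do not depend on $\tau$.

\subsection{Population level}

By construction, $\|\psi\|\le L$, and $\psi$ is $\alpha$-H\"older with constant $L$ and Lipschitz with constant $C\tau^{-1/4}$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\|\Theta\|_F\le2\dist(B)$ and $\dist(B^+)\le\|\hat\Theta-\Theta\|_F$.
\item $\|F(BZ)\|_{L^2}\le C\tau$, \ $\|\nabla F(BZ)\|_{L^2}\le C\tau^\alpha$, \ and $\|\psi(Z)-\nabla g_B(Z)\|_{L^2}\le C\tau^{\alpha/4}$.
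\item $\E[\psi(Z)\psi(Z)^\top]\succeq(\gamma/4)I_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The singular values of $A^\top B$ are at least $(1-\dist(B)^2)^{1/2}\ge1/2$, which gives the first claim. The matrix $G:=B+B_\perp\hat\Theta^\top$ satisfies $G^\top G\succeq I$. By \eqref{eq:theta},
\[
\dist(B^+)\le\|(I-P)G\|_F=\|(I-P)B_\perp(\hat\Theta-\Theta)^\top\|_F\le\|\hat\Theta-\Theta\|_F .
\]

(b) We have $X-BZ=B_\perp W$, and both $A^\top B_\perp$ and $B_0^\top B_\perp$ have Frobenius norm at most $C\tau$. Replacing $X$ by $BZ$ therefore changes $f$ and $f_0$ by at most $C\tau$ in $L^2$, and their gradients by at most $C\tau^\alpha$. Now use \eqref{eq:pilot} and $\|\psi(z)-B^\top\nabla f_0(Bz)\|\le L\tau^{\alpha/4}$.

(c) By the proof of (b), $\psi(Z)$ is within $C\tau^{\alpha/4}$ of $B^\top A\nabla g(A^\top X)$ in $L^2$. The claim follows from \ref{A2} and the bound on the singular values in (a).
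\end{proof}

The next lemma replaces a lower bound on the density. For a grid of cubes of side $b\le1$ and $\kappa\in(0,1)$, call a cube $Q$ \emph{$\kappa$-light} if $\PP(Z\in Q)<\kappa b^d$. For a matrix $\Delta\in\R^{d\times(D-d)}$, put $\mathsf v_\Delta(z):=\Var(\psi(z)^\top\Delta W\mid Z=z)$.

\begin{lemma}\label{lem:anti}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $Z$ falls in a $\kappa$-light cube with probability at most $C\kappa^{1/(2d)}$.
\item If $Z_1,\dots,Z_q$ are independent copies of $Z$ and $Q$ is not $\kappa$-light, then
\[
\E\big[\det[\pp(t_1)|\cdots|\pp(t_q)]^2\,\one\{Z_1,\dots,Z_q\in Q\}\big]\ge c\,\kappa^{q(2s_1+1)}b^{dq},
\]
where $t_i$ is the position of $Z_i$ when $Q$ is rescaled to $[0,1)^d$.
\item There is $c_0>0$ such that $\E[\mathsf v_\Delta(Z)\one_{\mathcal G}(Z)]\ge c$ whenever $\|\Delta\|_F=1$ and $\PP(Z\notin\mathcal G)\le c_0$.
\end{enumerate}
\end{lemma}

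\begin{proof}
(a) The probability is at most $\PP(\|Z\|>\rho)+C\kappa\rho^d$ for every $\rho\ge1$. Take $\rho=\kappa^{-1/(2d)}$ and use Chebyshev's inequality.

(b) By Andr\'eief's identity, the expectation equals $q!\det\E[\pp(t_1)\pp(t_1)^\top\one\{Z_1\in Q\}]$. The Remez inequality \cite{BG} states that a polynomial $p\ne0$ of degree at most $s_1$ satisfies $|p|\le\epsilon\max_{[0,1]^d}|p|$ on a subset of $[0,1]^d$ of volume at most $4d\epsilon^{1/s_1}$. Take $\epsilon=c\kappa^{s_1}$. By \ref{A3}, this subset carries at most half of the mass of $Q$. Hence all eigenvalues of the matrix above are at least $c\kappa^{2s_1+1}b^d$.

(c) Let $c_0:=\gamma/(16L^2)$, and let $U$ be an orthonormal basis of the row space of $\Delta$. Given $Z$, the event
\[
\mathcal E:=\big\{|\psi(Z)^\top\Delta(W-\E[W|Z])|<\epsilon\|\Delta^\top\psi(Z)\|\big\}
\]
confines $U^\top W$ to a slab of width $2\epsilon$. By \ref{A3}, the vector $(Z,U^\top W)$ has a density bounded by $M$. So $\PP(\mathcal E)\le C\rho^{-2}+C\rho^{2d}\epsilon$ for all $\rho\ge1$, and we can fix $\epsilon$ such that $\PP(\mathcal E)\le c_0$. By Lemma \ref{lem:geom}(c),
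\[
\E[\mathsf v_\Delta\one_{\mathcal G}]\ge\epsilon^2\,\E\big[\|\Delta^\top\psi(Z)\|^2\one_{\mathcal G}\one_{\mathcal E^c}\big]\ge\epsilon^2(\gamma/4-2c_0L^2)=\epsilon^2\gamma/8 .\qedhere
\]
\end{proof}

\subsection{Finite sample guarantees}

Sums over $Q$ run over matched cubes, and sums over $i$ over the $m$ observations in $Q$. Because the batch size is Poisson, the contents of different cubes are independent. The next lemma holds for every integer $J\ge1$.

\begin{lemma}\label{lem:cubes}
Let $H\ge0$ be a function of one observation.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\E\sum_Q\sum_iH(X_i,Y_i)\le Cn\,\E H(X,Y)$.
\item Suppose that $\|H(X,Y)\|_{\psi_1}\le C$, and that $H_Q$ is a function of the observations in $Q$ with $|H_Q|\le\sum_iH(X_i,Y_i)$. Then $|\sum_QH_Q-\E\sum_QH_Q|\le C(\sqrt{nw}+w)$ with probability at least $1-2e^{-w}$.
\item $\E\sum_Q\langle\Delta,\xi_Q\rangle^2\ge cn$ whenever $\|\Delta\|_F=1$.
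\end{enumerate}
\end{lemma}

\begin{proof}
The contribution of a cube $Q$ to $\E\sum_QH_Q$ is
\begin{equation}\label{eq:poisson}
e^{-\nu\PP(Z\in Q)}\frac{\nu^m}{m!}\,\E\big[H_Q\,\one\{Z_1,\dots,Z_m\in Q,\ Z_1,Z_2\text{ in the same subcube}\}\big],
\end{equation}
where the last expectation is over $m$ independent observations. By \ref{A3}, a cube has mass at most $M/\nu$, and a subcube at most $MJ^{-d}/\nu$. Integrating out all observations but the $i$-th gives (a).

Applying (a) to $H^k$ gives $\sum_Q\E|H_Q|^k\le n\,k!\,C^k$ for all $k\ge1$, where $H_Q=0$ on unmatched cubes. Then (b) is Bernstein's inequality \cite[Theorem 2.10]{BLM}.

For (c), note that the $W_i$ are independent given $Z_1,\dots,Z_m$. Hence
\[
\E[\langle\Delta,\xi_Q\rangle^2\mid Z_1,\dots,Z_m]\ge(\det V)^2\,\mathsf v_\Delta(Z_1).
\]
Let $\mathcal G$ be the set of points for which neither the cube nor the subcube is $\kappa$-light. By Lemma \ref{lem:anti}(a), we can fix $\kappa$ so that $\PP(Z\notin\mathcal G)\le c_0$. In \eqref{eq:poisson}, restrict to $Z_1\in\mathcal G$, integrate out $Z_2$, and apply Lemma \ref{lem:anti}(b) to $Z_3,\dots,Z_m$. Summing over $Q$ gives the lower bound
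\[
c\,\nu^{q+2}h^{dq}(h/J)^d\,\E[\mathsf v_\Delta\one_{\mathcal G}]=cn\,\E[\mathsf v_\Delta\one_{\mathcal G}],
\]
and Lemma \ref{lem:anti}(c) concludes the proof.
\end{proof}

\begin{proposition}[One step]\label{prop:step}
Let $\tau$ be a sufficiently small constant, $u\ge1$, $v=D+u$ and $\nu\ge Cv$. With probability at least $1-e^{-u}$,
\[
\dist(B^+)\le\tfrac14\dist(B)+C\,r(\nu,v).
\]
\end{proposition}

\begin{proof}
The choice of $J$ gives
\begin{equation}\label{eq:J}
h^s/J+\sqrt{v/n}\le C\,r(\nu,v)\le C(v/\nu)^{1/(d+2)} .
\end{equation}
Thus $h$ and $v/n$ are as small as we wish. We apply Lemma \ref{lem:cubes}(b) with $w=Cv$. This allows a union bound over a $1/4$-net of the unit sphere of $\R^{d\times(D-d)}$, which has at most $9^{dD}$ elements.

\emph{Design.} For $\|\Delta\|_F=1$ we have $\langle\Delta,\xi_Q\rangle^2\le C\sum_i\|\Delta W_i\|^2$. By the net argument, the Gram operator $\Sigma:=\sum_Q\xi_Q\otimes\xi_Q$ is within $C\sqrt{nv}$ of its mean in operator norm. Lemma \ref{lem:cubes}(c) then gives $\Sigma\succeq cnI$. Taking $H=1$ shows that there are at most $Cn$ matched cubes.

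By \eqref{eq:theta}, $R_Q=\langle\Theta,\xi_Q\rangle+b_Q+e_Q+\zeta_Q$, where $b_Q:=\sum_ic_ig_B(Z_i)$, $\zeta_Q:=\sum_ic_i\zeta_i$ and
\[
e_Q:=\sum_ic_i\big[g_B(Z_i+\Theta W_i)-g_B(Z_i)-\psi(Z_1)^\top\Theta W_i\big].
\]
The normal equations give
\begin{equation}\label{eq:ols}
\|\hat\Theta-\Theta\|_F\le\frac C{\sqrt n}\Big(\sum_Q(b_Q^2+e_Q^2)\Big)^{1/2}+\frac Cn\Big\|\sum_Q\zeta_Q\xi_Q\Big\|_F .
\end{equation}

\emph{Bias.} By \eqref{eq:contrast}, we may subtract from $g_B$ its Taylor polynomial of degree $s_1$ at $Z_1$. Hence $|b_Q|\le C(h/J)^s+Ch^s/J\le Ch^s/J$.

\emph{Noise.} The terms $\zeta_Q\xi_Q$ are centered, and $|\zeta_Q\langle\Delta,\xi_Q\rangle|\le C\sum_i(\zeta_i^2+\|\Delta W_i\|^2)$. The net argument gives $\|\sum_Q\zeta_Q\xi_Q\|_F\le C\sqrt{nv}$.

\emph{Linearization.} Since $\nabla g_B$ and $\psi$ are bounded and $\alpha$-H\"older, $|e_Q|\le C\sum_i\|\Theta W_i\|\,\epsilon(X_i)$, where
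\[
\epsilon(X):=1\wedge\big(\|\nabla g_B(Z)-\psi(Z)\|+\|\Theta W\|^\alpha+h^\alpha\big).
\]
If $\Theta=0$, then $e_Q=0$. Otherwise let $H:=\epsilon^2\|\Theta W\|^2/\|\Theta\|_F^2$, so that $\|H\|_{\psi_1}\le C$. By Cauchy--Schwarz, $\epsilon\le1$ and Lemma \ref{lem:geom}, we have $\E H\le C\|\epsilon\|_{L^2}\le C(\tau^{\alpha/4}+h^\alpha)$. Lemma \ref{lem:cubes} yields
\[
\sum_Qe_Q^2\le Cn\|\Theta\|_F^2\big(\tau^{\alpha/4}+h^\alpha+\sqrt{v/n}\big).
\]
No constant so far depends on $\tau$. Fixing $\tau$ small and taking $\nu/v$ large, \eqref{eq:ols} becomes
\begin{equation}\label{eq:contract}
\|\hat\Theta-\Theta\|_F\le\tfrac1{16}\|\Theta\|_F+Ch^s/J+C\sqrt{v/n}.
\end{equation}
The claim follows from \eqref{eq:J} and Lemma \ref{lem:geom}(a).
\end{proof}

\begin{theorem}\label{thm:upper}
Let $s>1$, $D>d\ge1$, $u\ge1$ and $N\ge C(D+u)$. For every model in $\mathcal M$, with probability at least $1-e^{-u}$, Algorithm \ref{alg} satisfies
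\[
\|\hat P-P\|_F\le C\left(\sqrt{\frac{D+u}N}+\frac{(D+u)^{1/(d+2)}}{N^{(s+1)/(d+2)}}\right).
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:pilot} with $u+2$, and Proposition \ref{prop:step} conditionally at step $k$ with $u+k+1$. The sample is exhausted with probability at most $e^{-cN}$. The total failure probability is therefore at most $e^{-u}$.

We have $\nu_k/v_k\ge c\sqrt{N/v}/k_*$, which is as large as we wish when $N/v$ is large. So the proposition applies, and by \eqref{eq:J} it preserves the condition $\dist(B)\le\tau/\sqrt\gamma$ from one step to the next. Moreover, $r(\nu_k,v_k)\le C\sqrt{k2^k}\,r(N,v)$. This follows from \eqref{eq:mean} if $d\le2s$, and from $(s+1)/(d+2)<1/2$ otherwise. The final estimate thus satisfies
\[
\dist(B)\le C4^{-k_*}+C\sum_{k\ge1}4^{-k}\sqrt{k2^k}\;r(N,v)\le C\,r(N,v).\qedhere
\]
\end{proof}

\subsection{Two refinements}

Under LCM no matching is needed. This reflects the double robustness observed in \cite{MZ}.

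\begin{theorem}\label{thm:lcm}
In the setting of Theorem \ref{thm:upper}, there is an estimator that satisfies the same bound on all of $\mathcal M$. On every model in $\mathcal M$ with $\E[X|PX]=PX$, it also satisfies $\|\hat P-P\|_F\le C\sqrt{(D+u)/N}$ with probability at least $1-e^{-u}$.
\end{theorem}

\begin{proof}
Assume LCM first. Modify the step by taking a batch of size $n=\lfloor\nu\rfloor$ and one row per observation, namely $R_i:=Y_i-f_0(BZ_i)$ and $\xi_i:=\psi(Z_i)W_i^\top$. Then
\[
R_i=\langle\Theta,\xi_i\rangle+e_i+\zeta_i-F(BZ_i),
\]
where $e_i$ is $e_Q$ for $m=1$ and $c_1=1$. The design, noise and linearization bounds of Proposition \ref{prop:step} carry over, by Bernstein's inequality for independent rows and Lemma \ref{lem:anti}(c) with $\mathcal G=\R^d$.

The remaining term is $n^{-1}\sum_i\Psi(Z_i)W_i^\top$, with $\Psi(z):=F(Bz)\psi(z)$. By the same net argument, it is within $C\sqrt{v/n}$ of its mean. Let $\bar Z:=B^\top PX$, so that $\|Z-\bar Z\|_{L^8}\le C\dist(B)$. LCM and Lemma \ref{lem:geom}(b) give
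\[
\|\E[\Psi(\bar Z)W^\top]\|_F=\|\E[\Psi(\bar Z)(B_\perp^\top PX)^\top]\|_F\le C\tau\dist(B).
\]
Next, $\E[WW^\top]\preceq CI$ implies $\|\E[(\Psi(Z)-\Psi(\bar Z))W^\top]\|_F\le C\|\Psi(Z)-\Psi(\bar Z)\|_{L^2}$, and
\[
\|\Psi(Z)-\Psi(\bar Z)\|\le C\|Z-\bar Z\|\big(\tau^{-1/4}|F(BZ)|+\|\nabla F(BZ)\|+\|Z-\bar Z\|^\alpha\big).
\]
Since $F$ and $\nabla F$ are bounded, Lemma \ref{lem:geom}(b) shows that the last factor has $L^4$ norm at most $C\tau^{\alpha/4}$. Hence $\|\E[\Psi(Z)W^\top]\|_F\le C\tau^{\alpha/4}\dist(B)$.

For small $\tau$ we obtain Proposition \ref{prop:step} with $\sqrt{v/\nu}$ in place of $r(\nu,v)$. Iterating gives an estimate $\hat P'$ with error at most $C_1\sqrt{v/N}$ under LCM. Enlarge $C_1$ so that the MPLS estimate $\hat P$ has error at most $C_1r(N,v)$, and run both with $u+1$. Output $\hat P'$ if $\|\hat P'-\hat P\|_F\le2C_1r(N,v)$, and $\hat P$ otherwise. The error is at most $3C_1r(N,v)$ for every model, and under LCM the output is $\hat P'$.
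\end{proof}

For $d>2s$, the $q$ correcting observations have weights of order $1/J$, so their noise is negligible. One can accept more of this noise in return for a smaller bias. Appendix \ref{app:log} uses this to prove the following.

\begin{theorem}\label{thm:log}
Let $d>2s$, and fix $D>d$ and $u\ge1$. There are $c>0$ and an estimator such that, for all large $N$ and all models in $\mathcal M$, with probability at least $1-2e^{-u}$,
\[
\|\hat P-P\|_F\le N^{-\frac{s+1}{d+2}}(\log N)^{-c}.
\]
\end{theorem}

\section{Minimax rates}\label{sec:minimax}

The lower bound holds in every neighborhood of a given model. Fix a law $\mu_*$ on $\R^D$ that is sub-Gaussian and satisfies \ref{A3}, an index matrix $A_*$, and a link $g_*$ with $\|g_*\|_{C^s}<\infty$ and $|g_*|\le1/4$. For $\eta\in(0,1/4)$, let $\mathcal U_\eta$ be the set of models \eqref{eq:model} with $Y\in\{-1,1\}$ and $X\sim\mu$ such that
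\[
\|g-g_*\|_{C^s}\le\eta,\qquad\|A-A_*\|_F\le\eta,\qquad d\mu/d\mu_*\le1+\eta .
\]
These models also satisfy the assumption of \cite{KLV} that $Y$ is independent of $X$ given $PX$.

\begin{theorem}\label{thm:lower}
Let $s>1$ and $D>d>2s$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item With $\delta_N:=N^{-\frac{s+1}{d+2}}(\log N)^{-4d-3}$,
\[
\liminf_{N\to\infty}\ \inf_{\hat P}\ \sup_{\mathcal U_\eta}\ \PP\big(\|\hat P-P\|_F>\delta_N\big)\ge\tfrac12 .
\]
\item If the supremum is further restricted to $d\mu/d\mu_*\ge1-\eta$, the same holds with $\delta_N:=N^{-\frac{s+1}{d+2}}e^{-C\sqrt{\log N}}$, where $C=C(d,s,\eta)$.
\end{enumerate}
\end{theorem}

Taking $\mu_*$ Gaussian in (b) shows that an approximate form of LCM does not suffice for $N^{-1/2}$-consistency, even if the approximation is uniform in the density ratio.

\paragraph{Proof sketch.}
Rotating the index space by an angle $\delta$ changes $f$ by about $\delta$. On a cell of side $h\approx N^{-1/d}$, the link can be perturbed by $h^s$. So it can cancel this change at the observed points, unless two of them are closer than $h/J$, with $J\approx h^s/\delta$. There are about $NJ^{-d}$ such pairs, and they cannot detect the rotation if $NJ^{-d}\delta^2\ll1$. This gives $\delta\approx N^{-(s+1)/(d+2)}$.

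The perturbation is not allowed to depend on the sample. We therefore correlate it with a random design density in such a way that its posterior law performs the cancellation. The full proof is in Appendix \ref{app:lower}.

\medskip
Let $\mathcal R_N$ be the infimum of all $t$ for which some estimator satisfies $\sup_{\mathcal M}\PP(\|\hat P-P\|_F>t)\le1/4$.

\begin{corollary}\label{cor:minimax}
Let $s>1$. Let $L,\sigma,M$ be large enough and $\gamma$ small enough in terms of $d$ and $s$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $N\ge CD$ and $D\ge N^{1-2s/d}$, then $c\sqrt{D/N}\le\mathcal R_N\le C\sqrt{D/N}$. The second condition always holds for $d\le2s$.
\item If $d>2s$ and $D$ is fixed, then for all large $N$,
\[
N^{-\frac{s+1}{d+2}}(\log N)^{-4d-3}\le\mathcal R_N\le N^{-\frac{s+1}{d+2}}(\log N)^{-c}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds follow from Theorems \ref{thm:upper} and \ref{thm:log} and from \eqref{eq:mean}. For the lower bounds take $\mu_*=\mathcal N(0,I_D)$ and $g_*(z)=(4d)^{-1}\sum_j\sin z_j$. Then $\E[\nabla g_*\nabla g_*^\top]$ is positive definite. On $\mathcal U_\eta$ we have $\int|d\mu-d\mu_*|\le2\eta$, so $\mathcal U_\eta\subset\mathcal M$ for small $\eta$. Thus (b) follows from Theorem \ref{thm:lower}.

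For (a), keep $\mu_*$ and $g_*$, and replace the first column $a_1$ of $A_*$ by $a_1\cos\delta+e\sin\delta$. Let $e$ range over a $1/2$-separated set of at least $2\vee e^{c(D-d)}$ unit vectors orthogonal to $\Img(A_*)$. The resulting projections are $c\delta$-separated, and the laws of the sample have pairwise Kullback--Leibler divergence at most $CN\delta^2$. Take $\delta=c\sqrt{(D-d)/N}$ and note that $D-d\ge D/(d+1)$. Fano's lemma gives the claim, or Le Cam's lemma if $D-d$ is bounded \cite[Chapter 2]{T}.
\end{proof}

\begin{remark}[The range $s>1$]
For links that are merely Lipschitz, \ref{A2} is satisfied by $c\epsilon\sum_j\sin(z_j/\epsilon)$ with Gaussian $X$ and arbitrarily small $\epsilon$. No estimator is then uniformly consistent. So $s>1$ is the full range in which the problem is meaningful on $\mathcal M$.
\end{remark}

\section{Regression in the reduced space}\label{sec:regression}

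Fix $D$, and suppose that $|f|\le1$ and that $\Var(\zeta|X)$ is bounded. In \cite[Section 4.2]{KLV} it is shown that, for a projection $\hat P$ independent of the sample with $\|\hat P-P\|\le1/2$, truncated piecewise polynomial regression on the projected data has mean squared error at most $C(\log N)^C(N^{-2s/(2s+d)}+\|\hat P-P\|^2)$.

Run MPLS on half of the sample with $u=\log N$, and this regression on the other half. By \eqref{eq:mean}, $\|\hat P-P\|^2\le C(N^{-1}\log N+N^{-2s/d})$ outside an event of probability $1/N$. Hence
\[
\E\big(\hat f(X)-f(X)\big)^2\le C(\log N)^C\,N^{-\frac{2s}{2s+d}}
\]
for every $d$ and every $s>1$. The loss of $N^{-1/2}$-consistency for $d>2s$ therefore does not affect the exponent of the regression rate.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:pilot}}\label{app:pilot}

Fix $\epsilon>0$. Take an $\epsilon$-net of the orthonormal $D\times d$ matrices in Frobenius norm, with at most $(C/\epsilon)^{dD}$ elements. By Arzel\`a--Ascoli, take a finite subset of $\{\|\tilde g\|_{C^s}\le L\}$ that is $\epsilon$-dense for the uniform norm on $\{\|z\|\le1/\epsilon\}$. Some composition $\tilde f=\tilde g(\tilde A^\top\cdot)$ of their elements is within $C\epsilon$ of $f$ in $L^2$.

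For each composition, the excess loss $(Y-\tilde f(X))^2-\zeta^2$ has mean $\|\tilde f-f\|_{L^2}^2$ and sub-Gaussian norm at most $C$. Hoeffding's inequality and a union bound give $\|F(X)\|_{L^2}\le C\epsilon$ with probability $1-e^{-u}$, once the sample size exceeds $C_\epsilon(D+u)$.

Write $F(x)=\tilde F(U^\top x)$, where $U$ has $k\le2d$ orthonormal columns and $\|\tilde F\|_{C^s}\le2L$. Fix $t,\rho>0$. Cover the ball of radius $\rho$ in $\R^k$ by cubes on which $\nabla\tilde F$ varies by at most $t/(2\sqrt k)$. If such a cube contains a point where $\|\nabla\tilde F\|>t$, then one partial derivative has constant sign and modulus at least $t/(2\sqrt k)$ throughout the cube. The set $\{|\tilde F|\le\sqrt\epsilon\}$ then meets the cube in volume at most $C_t\sqrt\epsilon$. By \ref{A3} and Chebyshev's inequality,
\[
\PP(\|\nabla F(X)\|>t)\le C\rho^{-2}+C\epsilon+C_{t,\rho}\sqrt\epsilon .
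\]
Since $\|\nabla F\|\le2L$, choosing first $t$ and $\rho$, and then $\epsilon$, gives \eqref{eq:pilot}.\qed

\subsection{Proof of Theorem \ref{thm:log}}\label{app:log}

Constants may now depend on $D$ and $u$. In Algorithm \ref{alg} every step has $\nu\ge c\sqrt N$ and $v\le C\log\nu$. We modify $J$ and the responses $R_Q$, using a truncated geometric series in the spirit of the higher-order corrections of \cite{RLTV}.

\paragraph{The modified step.}
Let $k_0:=\lceil\sqrt{\log\nu}\rceil$ and $\Lambda:=\lceil k_0^{2/(s-1)}\rceil$. Let $J$ be a multiple of $\Lambda$, to be chosen so that both $J$ and $n=\nu J^{-d}$ exceed a fixed positive power of $\nu$. Besides the main batch, draw $k_0$ auxiliary Poisson batches of mean $\nu/k_0$ each. Subdivide each cube into cubes of side $h/\Lambda$. For a matched cube $Q$, let $Q'$ be the one that contains $Z_1$ and $Z_2$.

If auxiliary batch $l$ has exactly $q$ points in $Q'$, let $d_l$ be the absolute value of the determinant in Lemma \ref{lem:anti}(b) for these points and $Q'$. Otherwise let $d_l:=0$. When $d_l>0$, let $\hat p_l$ be the polynomial of degree at most $s_1$ that interpolates their responses. Then $\hat p_l(Z_2)-\hat p_l(Z_1)$ is a combination of these responses with coefficients at most $C\Lambda/(Jd_l)$. Put
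\[
\chi_l:=C_0^{-1}(k_0\Lambda^d)^qd_l^2,\qquad\omega_l:=\chi_l\prod_{j<l}(1-\chi_j),\qquad\omega_0:=\prod_{j\le k_0}(1-\chi_j),
\]
so that $\omega_0+\dots+\omega_{k_0}=1$. We replace $R_Q$ by
\[
R'_Q:=c_1(Y_1-Y_2)+\omega_0\sum_{i\ge3}c_iY_i+c_1\sum_{l\ge1}\omega_l\big(\hat p_l(Z_2)-\hat p_l(Z_1)\big),
\]
omitting the terms with $d_l=0$, and we keep $\xi_Q$.

The difference $R'_Q-R_Q$ is a combination of responses. Its coefficients depend only on the projected points, and their absolute sum is at most $\nu^{o(1)}/J$, because $(Ck_0\Lambda^d)^{Ck_0}=\nu^{o(1)}$. Split each response as $g_B(Z)+[f(X)-g_B(Z)]+\zeta$. This gives
\[
R'_Q=\langle\Theta,\xi_Q\rangle+e_Q+\zeta_Q+b'_Q+e'_Q+\zeta'_Q .
\]
Here $b'_Q$ is the contrast $R'_Q$ applied to the values $g_B(Z)$, while $e'_Q$ and $\zeta'_Q$ are $R'_Q-R_Q$ applied to the other two parts.

\paragraph{Mean bias.}
Condition on the main batch. By \ref{A3}, $\PP(d_l>0)\le C(k_0\Lambda^d)^{-q}$. So we can fix $C_0$ such that $x:=\E\chi_l\le1$, and also $\E[\chi_l/d_l;\,d_l>0]\le C$. If $Q'$ is not $\kappa$-light, Lemma \ref{lem:anti}(b) gives $x\ge c\kappa^{C}$.

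We have $b'_Q=\omega_0b_Q+c_1\sum_l\omega_l\beta_l$, where $\beta_l$ is the contrast $Y_1-Y_2+\hat p_l(Z_2)-\hat p_l(Z_1)$ applied to $g_B$. This contrast annihilates polynomials of degree at most $s_1$. Taylor expansion at $Z_1$ gives $|\beta_l|\le Ch^s\Lambda^{1-s}/(Jd_l)$. Since the auxiliary batches are independent, the conditional mean $\bar b_Q$ of $b'_Q$ satisfies
\[
|\bar b_Q|\le C\frac{h^s}J\big((1-x)^{k_0}+k_0\Lambda^{1-s}\big)\le C\frac{h^s}J\big(e^{-xk_0}+k_0^{-1}\big).
\]
Take $\kappa=k_0^{-c}$ with $c$ so small that $x\ge k_0^{-1/2}$ when $Q'$ is not $\kappa$-light. We count the remaining cubes by Lemma \ref{lem:anti}(a) and Lemma \ref{lem:cubes}, with $H$ the indicator that $Z$ lies in a $\kappa$-light cube of side $h/\Lambda$. With the same confidence as in Proposition \ref{prop:step}, for some $c_*>0$,
\[
\sum_Q\bar b_Q^2\le Cn\,(h^s/J)^2(\log\nu)^{-2c_*}.
\]

\paragraph{Fluctuations.}
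A given cube is matched with probability at most $CJ^{-d}$, independently of the auxiliary batches. So Lemma \ref{lem:cubes}(a) also holds for the auxiliary observations in matched cubes, of which at most $qk_0$ per cube are used. The terms $(b'_Q-\bar b_Q+\zeta'_Q)\xi_Q$ are independent and centered, and $|b'_Q|\le\nu^{o(1)}/J$. Bounding products of second powers by sums of fourth powers, we get
\[
\E\Big\|\sum_Q(b'_Q-\bar b_Q+\zeta'_Q)\xi_Q\Big\|_F^2\le\nu^{o(1)}\frac n{J^2},\qquad
\E\sum_Q(e'_Q)^2\le\nu^{o(1)}\frac n{J^2}\|\Theta\|_F^2 .
\]
By Markov's inequality, the two quantities are at most $n/J$ and $n\|\Theta\|_F^2/J$ outside an event of probability $\nu^{-c}$. Treat $\bar b_Q$ and $e'_Q$ like $b_Q$ and $e_Q$ in \eqref{eq:ols}, and the centered terms like the noise. Then \eqref{eq:contract} becomes
\[
\|\hat\Theta-\Theta\|_F\le\tfrac18\|\Theta\|_F+C(\log\nu)^{-c_*}h^s/J+C\sqrt{v/n}.
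\]

Let $J$ be the least multiple of $\Lambda$ above $(\nu h^{2s}(\log\nu)^{-2c_*})^{1/(d+2)}$. Since $d>2s$, both $J$ and $n$ grow polynomially in $\nu$, as required. The last two terms are at most
\[
C\sqrt v\,\nu^{-\frac{s+1}{d+2}}(\log\nu)^{-c_*d/(d+2)}.
\]
We now iterate as in Theorem \ref{thm:upper}. The additional failure probability $k_*N^{-c}$ tends to zero, and the constants are absorbed by decreasing the power of the logarithm.\qed

\subsection{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Throughout, $N$ is large, and constants may depend on $\mu_*$, $g_*$ and $\eta$. Let $\ell:=\log N$. We treat both parts together, with the following parameters.
\begin{center}
\begin{tabular}{lllll}
(a) & $\rho=\ell^{-7d-2}$, & $K=\lfloor\ell\rfloor$, & $\lambda=1$, & $\Gamma=1$;\\
(b) & $\rho=e^{-\sqrt\ell}$, & $K=\lceil3\sqrt\ell\rceil$, & $(1-\lambda)^{6^d}=1-\eta$, & $\Gamma=(4/\lambda)^K$.
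\end{tabular}
\end{center}
With $R:=C\sqrt\ell$, set
\[
h:=(\rho/N)^{1/d},\qquad\delta:=\frac{(\rho/N)^{(s+1)/(d+2)}}{\Gamma\ell},\qquad J:=\frac{h^s}{\Gamma\delta R}=N^{\frac{d-2s}{d(d+2)}+o(1)}.
\]
Then $\delta/2\ge\delta_N$. Since $d>2s$, $J$ grows polynomially, and $J\le N$.

Fix a unit vector $e\perp\Img(A_*)$. Let $A_0:=A_*$, and obtain $A_1$ by replacing the first column $a_1$ of $A_*$ by $a_1\cos\delta+e\sin\delta$. The two projections are at distance $\sqrt2\sin\delta>\delta$. Write $z:=A_0^\top x$ and $z':=A_1^\top x$, and let
\[
\mathcal X:=\{x:\|z\|_\infty\le R,\ |e^\top x|\le R\}.
\]
We choose the constant in $R$ so that $\mu_*(\mathcal X^c)\le N^{-2}$. On $\mathcal X$ we have $\|z'-z\|\le2\delta R$, which is much smaller than $h^s$.

\paragraph{Local perturbations.}
Let $\chi\ge0$ be smooth and supported in $[-1,1]^d$, with $\sum_{j\in\mathbb Z^d}\chi(\cdot-j)=1$. Let $\varphi$ be smooth with values in $[0,1]$, equal to $1$ on $[-1,1]^d$ and supported in $[-2,2]^d$. Put $\phi:=\varphi^{n_0}$ for a fixed integer $n_0>d/(s-1)$.

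For each $j\in\mathbb Z^d$ with $\|hj\|_\infty\le R+h$, put $t:=z/h-j$ and $t':=z'/h-j$, and define the \emph{cell} $\mathcal X_j:=\{x\in\mathcal X:\|t\|_\infty<3\}$. There are at most $(CR/h)^d$ cells. We fix $j$ until the last paragraph of the proof.

For a polynomial $a=\sum_\beta a_\beta e_\beta$, with $e_\beta(t):=(t/4)^\beta$, let $\|a\|:=\sum_\beta|a_\beta|$. On $[-7/2,7/2]^d$, its derivatives of any fixed order are bounded by $C\|a\|$, whatever the degree. The local parameter is $\vartheta=(a,\pi)$ in the convex set
\[
\mathcal C_\lambda:=\{a:\deg a\le K,\ \|a\|\le1\}\times\{\pi:\mathcal X_j\to[1-\lambda,1]\text{ measurable}\},
\]
and $\vartheta_*:=(0,1)$. The function $\pi$, extended by $1$ outside the cell, will multiply the design density. With a small constant $\varsigma$, the cell contributes to the regression function under the two hypotheses
\[
F^0_a(x):=\varsigma h^s(\phi a)(t),\qquad F^1_a(x):=\varsigma h^s(\phi a)(t')+\chi(t)\big(g_*(z')-g_*(z)\big).
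\]
Both vanish on $\mathcal X\setminus\mathcal X_j$.

Let $\|a\|\le1$ and $b:=2\delta R/h\le h^{s-1}$. On the cell, $|(\phi a)(t')-(\phi a)(t)|\le Cb(\varphi(t)+b)^{n_0-1}$. Where $\varphi(t)\ge h^{s-1}$, this is at most $Cbh^{1-s}\phi(t)$, and also $\chi\le\phi$. Elsewhere $\chi(t)=0$ and the bound is $Ch^{(s-1)n_0}=o(1/N)$. Hence there is a function $r_a$ on the cell such that
\begin{equation}\label{eq:r}
\big|F^1_a(x)-F^0_a(x)-\varsigma h^s\phi(t)\,r_a(x)\big|\le\frac1N,\qquad|r_a|\le\frac{C\delta R}{h^s}=\frac C{\Gamma J}.
\end{equation}

\paragraph{Cardinal polynomials.}
For a function $T$ on $\mathcal X_j^k$, let $\|T\|_\otimes$ be the infimum of $\sum_l|w_l|$ over the countable expansions $T=\sum_lw_l\prod_i\psi_{li}(x_i)$ with measurable $|\psi_{li}|\le1$. For a polynomial-valued function $T=\sum_\beta T_\beta e_\beta$, let $\|T\|_\otimes:=\sum_\beta\|T_\beta\|_\otimes$. These norms are submultiplicative. The next lemma is a version of the elementary construction in \cite{AL}, with explicit dependence on $k$.

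\begin{lemma}\label{lem:cardinal}
Let $1\le k\le K$ and $J_k:=J\ell^{-7k}$. There are polynomials $p_1,\dots,p_k$ of degree less than $k$, which depend on $t_1,\dots,t_k\in[-3,3]^d$ and are permuted along with these points, such that:
\begin{enumerate}[label=\textnormal{(\roman*)},nosep]
\item $p_i(t_l)=0$ for $l\ne i$, and $0\le p_i(t_i)\le1$;
\item $\|p_i\|_\otimes\le(C\ell)^kJ_k$;
\item $\mathcal B_i:=\{(t_1,\dots,t_k):p_i(t_i)\ne1\}$ has volume at most $(C\ell)^kJ_k^{-d}$, and is empty if $k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth $\theta\ge0$ supported in $\{1/2\le\|y\|\le2\}$, with $\sum_{n\ge0}\theta(2^ny)=1$ for $0<\|y\|\le1$. Let $y_{il}:=(t_i-t_l)/(6\sqrt d)$, and define
\[
p_i(t):=\sum_{(n_l)}\ \prod_{l\ne i}\theta(2^{n_l}y_{il})\,\frac{(t-t_l)^\top(t_i-t_l)}{\|t_i-t_l\|^2}.
\]
The sum runs over the tuples $(n_l)_{l\ne i}$ of nonnegative integers with $\prod_l2^{n_l}\le J_k$, and a factor is zero if $t_i=t_l$. Property (i) is immediate. For $k=1$ we get $p_1=1$, since $J_1\ge1$.

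The function $H(y):=\theta(y)y/\|y\|^2$ is smooth and compactly supported. The Fourier coefficients of $H(2^n\cdot)$ on $[-2,2]^d$ are therefore absolutely summable, uniformly in $n\ge0$. A sine or cosine of a linear form in $t_i-t_l$ has $\|\cdot\|_\otimes\le2$. So the factor with index $l$ has norm at most $C2^{n_l}$. There are at most $(C\ell)^{k-1}$ tuples, which gives (ii).

If $\theta(2^ny)\ne0$, then $2^n\le2/\|y\|$. Hence $p_i(t_i)=1$ unless $\prod_{l\ne i}\|y_{il}\|^{-1}>2^{-k}J_k$. Now apply Markov's inequality with exponent $d-1/\ell$. Since $\int_{\|y\|\le1}\|y\|^{-d+1/\ell}dy\le C\ell$ and $J_k^{1/\ell}\le e$, we obtain (iii).
\end{proof}

For $x_1,\dots,x_k\in\mathcal X_j$, define $T:=\sum_ir_a(x_i)p_i$, with $T:=0$ if $k=0$. This polynomial depends symmetrically on the points. By \eqref{eq:r} and Lemma \ref{lem:cardinal}, for $1\le k\le K$,
\begin{equation}\label{eq:T}
\|T\|_\otimes\le\Gamma^{-1}(C\ell^{-6})^k,\qquad
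\big|F^1_a(x_i)-F^0_{a+T}(x_i)\big|\le C\delta R\,\one_{\mathcal B_i}+\frac1N .
\end{equation}

\paragraph{Moment matching.}
The shift $a\mapsto a+T$ depends on the sample. We now reproduce its effect by a signed measure that does not. For $0\le k\le K$, points $x_i\in\mathcal X_j$ and real numbers $\kappa_i$, consider
\begin{equation}\label{eq:Phi}
\Phi(a,\pi):=\Psi(a)\prod_{i\le k}\pi(x_i),\qquad\Psi(a):=\prod_{i\le k}\big(1+\kappa_iF^0_a(x_i)\big).
\end{equation}

\begin{lemma}\label{lem:signed}
For every $\vartheta=(a,\pi)\in\mathcal C_\lambda$ there is a countably supported signed measure $S_\vartheta$ on $\mathcal C_\lambda$, of total variation at most $1/\ell$, such that for all $\Phi$ of the form \eqref{eq:Phi},
\[
\int\Phi\,dS_\vartheta=\Phi(a+T,\pi)-\Phi(a,\pi).
\]
In particular, taking $k=0$, $S_\vartheta$ has total mass zero.
\end{lemma}

\begin{proof}
A univariate polynomial $p$ of degree at most $2K$ satisfies Markov's inequality $|p'(0)|\le8K^2\max_{[0,1]}|p|$. By duality in finite dimension, $p'(0)$ is a fixed finite combination of values of $p$ on $[0,1]$, with total weight at most $8K^2$.

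Every $\Phi$ is a polynomial of degree at most $2K$ in $(a,\pi)$. Its derivative at $\vartheta_0\in\mathcal C_1$ in a direction $\vartheta'-\vartheta''$, with $\vartheta',\vartheta''\in\mathcal C_1$, is the difference of the derivatives along the segments from $\vartheta_0$ to $\vartheta'$ and to $\vartheta''$. By iteration, a mixed derivative in $n$ such directions is the integral of $\Phi$ against a finitely supported measure on $\mathcal C_1$. This measure does not depend on $\Phi$, and its total variation is at most $(16K^2)^n$.

Fix $1\le k\le K$. The directions $(0,\psi_1),\dots,(0,\psi_k)$ with $|\psi_i|\le1$, and $(e_{\beta_1},0),\dots,(e_{\beta_n},0)$, are all of the allowed type. Take the corresponding mixed derivative at the point $(a,0)$. By homogeneity in $\pi$, it vanishes unless $\Phi$ involves exactly $k$ points. In that case it equals
\begin{equation}\label{eq:derivative}
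D^n\Psi(a)[e_{\beta_1},\dots,e_{\beta_n}]\ \sum_{\text{permutations }\varpi}\ \prod_{i\le k}\psi_{\varpi(i)}(x_i).
\end{equation}
On the other hand, for $\Phi$ with $k$ points, Taylor's formula gives
\[
\Phi(a+T,\pi)-\Phi(a,\pi)=\sum_{n=1}^k\frac1{n!}\sum_{\beta_1,\dots,\beta_n}\big(\pi^{\otimes k}T_{\beta_1}\cdots T_{\beta_n}\big)\,D^n\Psi(a)[e_{\beta_1},\dots,e_{\beta_n}].
\]
The function in parentheses is symmetric in $x_1,\dots,x_k$, with $\|\cdot\|_\otimes\le\prod_l\|T_{\beta_l}\|_\otimes$. Expanding it into products and symmetrizing expresses the right-hand side as a combination of terms \eqref{eq:derivative}.

We obtain a measure that has the required integral for all $\Phi$ with $k$ points, and integral zero for all other $\Phi$. By \eqref{eq:T} and $K\le\ell$, its total variation is at most
\[
2\sum_{n=1}^k\frac{(16K^2)^{k+n}}{n!}\|T\|_\otimes^n\le\Gamma^{-1}(C\ell^{-2})^k .
\]
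The sum of these measures over $k$ has total variation at most $1/(\Gamma\ell)$. This proves the lemma in case (a).

In case (b), consider an atom $(a',\pi')$. The map $y\mapsto\Phi(a',1-y(1-\pi'))$ is a polynomial of degree at most $K$. By the extremal property of Chebyshev polynomials, its value at $1$ is a fixed finite combination of its values on $[0,\lambda]$, with total weight at most $(4/\lambda)^K=\Gamma$. Replacing each atom by this combination gives a measure on $\mathcal C_\lambda$.
\end{proof}

\paragraph{The priors.}
Regard $S$ and its variation $|S|$ as kernels on $\mathcal C_\lambda$, and let $\boldsymbol\delta_*$ be the point mass at $\vartheta_*$. Define
\[
\Pi_1:=w\sum_{n\ge0}\boldsymbol\delta_*|S|^n,\qquad\Pi_0:=\Pi_1+\Pi_1S,
\]
where $w\in[1-1/\ell,1]$ makes $\Pi_1$ a probability measure. Both measures are countably supported. Since $\Pi_1|S|=\Pi_1-w\boldsymbol\delta_*$, we have $\Pi_0\ge w\boldsymbol\delta_*$. So $\Pi_0$ is a probability measure as well, and both priors give mass at least $1-1/\ell$ to $\vartheta_*$. By Lemma \ref{lem:signed},
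\begin{equation}\label{eq:match}
\int\Phi\,d\Pi_0=\int\Phi(a+T,\pi)\,d\Pi_1(a,\pi)\qquad\text{for all }\Phi\text{ of the form \eqref{eq:Phi}}.
\end{equation}

\paragraph{Comparison on one cell.}
Let $\omega:\mathcal X_j\to[0,1]$ and $\bar f:\mathcal X_j\to[-1/2,1/2]$ be arbitrary measurable functions. They will describe the effect of the other cells. For $\iota\in\{0,1\}$, draw $(a,\pi)\sim\Pi_\iota$, and then a Poisson process on $\mathcal X_j\times\{-1,1\}$ with intensity
\[
4N\,\omega(x)\pi(x)\,\frac{1+y(\bar f(x)+F^\iota_a(x))}2\,\mu_*(dx).
\]
Let $\mathbb Q_\iota$ be the law of this process. Let $\mm$ be the intensity for $\iota=0$ and $\vartheta=\vartheta_*$. By \ref{A3}, the image of $\mm$ under $(x,y)\mapsto t$ has density at most $C\rho$, so $\mm$ has total mass $|\mm|\le C\rho$. Relative to $\mm$, the intensity above is
\[
U^\iota_\vartheta:=\pi\,(1+\kappa F^\iota_a)\in[0,2],\qquad\kappa:=\frac y{1+y\bar f}\in[-2,2].
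\]
Let $\mathcal L_\iota$ be the density of $\mathbb Q_\iota$ with respect to the Poisson law of intensity $\mm$. The atom at $\vartheta_*$ gives $\mathcal L_0\ge1/2$. The squared Hellinger distance therefore satisfies $H^2(\mathbb Q_0,\mathbb Q_1)\le2\E(\mathcal L_1-\mathcal L_0)^2$.

Under the Poisson law of intensity $\mm$, the likelihood ratios of two relative intensities $U$ and $U'$ have inner product $\exp\int(U-1)(U'-1)\,d\mm$. Expanding the exponential, we get
\begin{align*}
\E(\mathcal L_1-\mathcal L_0)^2&=\sum_{k\ge0}\frac1{k!}\Big\|\int(U^1_\vartheta-1)^{\otimes k}d\Pi_1-\int(U^0_\vartheta-1)^{\otimes k}d\Pi_0\Big\|^2_{L^2(\mm^k)}\\
&\le e^{2|\mm|}\sum_{k\ge1}\frac{2^k}{k!}\|E_k\|^2_{L^2(\mm^k)},
\end{align*}
where $E_k:=\int(U^1_\vartheta)^{\otimes k}d\Pi_1-\int(U^0_\vartheta)^{\otimes k}d\Pi_0$. For the inequality, expand $(U-1)^{\otimes k}$ over the $2^k$ subsets of the points and apply Cauchy--Schwarz.

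For $k>K$ we use $|E_k|\le2^k$. These terms contribute at most $\sum_{k>K}(C\rho)^k\le N^{-2}$. For $k\le K$, \eqref{eq:match} and \eqref{eq:T} give $|E_k|\le C^k\sum_i(\delta R\,\one_{\mathcal B_i}+1/N)$. By Lemma \ref{lem:cardinal}(iii),
\[
\|E_k\|^2_{L^2(\mm^k)}\le(C\rho\ell^{7d+1})^k\,\delta^2R^2J^{-d}+(C\rho)^kN^{-2}.
\]
Since $\rho\le\ell^{-7d-2}$, we conclude that, uniformly in $\omega$ and $\bar f$,
\begin{equation}\label{eq:cell}
H^2(\mathbb Q_0,\mathbb Q_1)\le C\big(\delta^2R^2J^{-d}+N^{-2}\big).
\end{equation}

\paragraph{Comparison of the full samples.}
Under hypothesis $\iota\in\{0,1\}$, draw the local parameters $(a_j,\pi_j)$ independently, each from the prior $\Pi_\iota$ of its cell. Take the index matrix $A_\iota$, and the link and design
\[
g(z):=g_*(z)+\varsigma h^s\sum_j(\phi a_j)(z/h-j),\qquad d\mu:=I^{-1}\prod_j\pi_j\,d\mu_*,
\]
where $I:=\int\prod_j\pi_j\,d\mu_*\le1$. The bumps have bounded overlap, so $\|g-g_*\|_{C^s}\le\eta$ for small $\varsigma$. Each point lies in at most $6^d$ cells, so $\E(1-I)\le6^d/\ell$. Thus, with prior probability tending to one, $I\ge1-\eta/2$ and the model belongs to $\mathcal U_\eta$. In case (b) we also have $d\mu/d\mu_*\ge(1-\lambda)^{6^d}=1-\eta$.

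Observe a sample whose size is Poisson with mean $4NI$. With probability tending to one, it has at least $N$ points and all of them lie in $\mathcal X$. Since the translates of $\chi$ sum to one, the regression function on $\mathcal X$ is
\[
g_*(z)+\sum_jF^\iota_{a_j}(x)
\]
under hypothesis $\iota$.

Color the cells by $j$ modulo $6$, so that cells of the same color are disjoint. Pass from hypothesis $0$ to hypothesis $1$ in $6^d$ stages, each time replacing $(F^0,\Pi_0)$ by $(F^1,\Pi_1)$ in all cells of one color. In a given stage, condition on the parameters of the other colors, which have the same law before and after. The process on $\mathcal X$ then splits into independent parts. There is one part for each cell of the current color, with conditional laws of the form $\mathbb Q_0$ and $\mathbb Q_1$, and a remainder whose law does not change.

By \eqref{eq:cell} and subadditivity, the conditional squared Hellinger distance in each stage is at most
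\[
C(R/h)^d\big(\delta^2R^2J^{-d}+N^{-2}\big)=CR^{2d+2}\,\Gamma^d\delta^{d+2}h^{-d(s+1)}+o(1)\le\frac C\ell+o(1).
\]
The total variation distance between the two hypotheses therefore tends to zero.

Suppose that an estimator had error at most $\delta_N\le\delta/2$ with probability at least $1/2+\epsilon$, uniformly on the stated class, for infinitely many $N$. Apply it to $N$ randomly chosen points of the Poisson sample, and select the nearer of the two projections. This test would succeed with probability at least $1/2+\epsilon-o(1)$ under each hypothesis, which is impossible.\qed

\end{document}
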